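\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\TSP}{\mathrm{TSP}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1.}\ }
\newcommand{\eop}{\hfill$\square$\par\medskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\bf On Trees and Tours with Bounded Loads in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two problems where points of the Euclidean plane must be joined to a common source, by branches or by tours, each carrying a bounded load. For the capacitated minimum spanning tree with unit demands, we construct a polynomial time approximation scheme. For vehicle routing with arbitrary unsplittable demands, we achieve the ratio $3/2+\ve$, where the constant $3/2$ is the best possible unless P${}={}$NP.
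\end{abstract}

\section{Introduction}

In the papers \cite{DR, EW} two problems were formulated, asking for the cheapest way to supply a set of customers from one source under a capacity constraint. In the {\it capacitated minimum spanning tree problem} \cite{EW}, the network is a tree and the constraint applies to each branch issuing from the source. In the {\it vehicle routing problem} \cite{DR}, the network is a family of closed tours.

The tree problem is NP-hard even in the Euclidean plane \cite{P}. For unit demands, the approximation ratio $3$ of \cite{AG} was lowered in the plane to $2.9$ in \cite{JR}. We know of no better published bound, and of no approximation scheme. For tours with unit demands, the quasi-polynomial schemes in \cite{DM, S} were very recently followed by a polynomial one \cite{FGMRS}. When demands are arbitrary and cannot be split, no ratio below $3/2$ is possible unless P${}={}$NP. Grandoni, Mathieu and Zhou \cite{GMZ} obtained the ratio $2+\ve$ in the plane, and left the remaining gap as an open question. The ratio $3/2+\ve$ is known for tree metrics \cite{MZ}. See \cite{W, ZX} for recent work on general metrics.

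Here we settle both questions in the plane. Trees can be approximated within $1+\ve$, and tours with arbitrary demands within $3/2+\ve$.

Our main tool resembles a device from ramified transport. To identify an optimal shape for tree branches, Bressan and Galtung \cite[Lemma 4.2]{BG} lay a {\it bypass} across a fan of pipes. Its load between two consecutive pipes is a partial sum of the old fluxes, and all deliveries remain the same. Our bypass carries partial sums of fluxes {\it modulo an integer $q$}. All fluxes then become multiples of $q$, while mass is exactly conserved. As a result, $O(\log n)$ fluxes can be described by $O(\log n)$ bits in total, and dynamic programming takes polynomial time.

Several other ingredients come from earlier work. Random dissections and portals are due to Arora \cite{A}, and the separate treatment of badly cut edges is in the spirit of \cite{CFS}. The reduction to annuli goes back to \cite{ACL}. We follow Sitters \cite{S} in its proof, and in replacing many tours of one type by a flow with one aggregate constraint. He rounds each flux separately, which leads to the running time $n^{O(\log\log n)}$. Large demands are grouped as in \cite{FL, GMZ}. Our method also yields a scheme for tours with unit demands. That result belongs to \cite{FGMRS} and is not claimed here; our proof does not rely on that paper, but may overlap with it in this case.

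Section 2 contains definitions and statements. In Sections 3 and 4 the bypass is used to solve an auxiliary problem. Section 5 collects properties of nearly optimal networks, from which the two main theorems are deduced in Sections 6 and 7.

\section{Statement of the main results}

\subsection{Networks with bounded loads}

Let $V$ be a set of $n$ customers and let $K\geq 1$ be an integer. Each customer $v$ has a position $x_v\in{\mathbb Q}^2$ and an integer demand $w_v\in[1,K]$. Positions may coincide. The source is at the origin, and the {\it load} of a set $S\subseteq V$ is $w(S)\doteq\sum_{v\in S}w_v$.

Graphs are drawn with straight edges, which may cross, and $|X|$ denotes the total length of a graph $X$. Call $\MST(S)$ the minimum length of a tree whose vertices are exactly the origin and the customers in $S$. Call $\TSP(S)$ the minimum length of a closed path through the same points. We consider two problems.

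\begin{itemize}
\item[{\bf (CT)}] Assuming $w_v=1$ for all $v$, find a partition $V=S_1\cup\cdots\cup S_m$ with $w(S_i)\leq K$ for all $i$, which minimizes $\sum_i\MST(S_i)$.
\item[{\bf (VR)}] For arbitrary demands, find a partition $V=S_1\cup\cdots\cup S_m$ with $w(S_i)\leq K$ for all $i$, which minimizes $\sum_i\TSP(S_i)$.
\end{itemize}

In both cases $m$ is free, and the minimum is denoted by $\OPT$. Problem (CT) is equivalent to finding a shortest spanning tree in which every branch at the origin contains at most $K$ customers. Customers at the origin can be served at no cost, and will be discarded.

\begin{remark}{\rm
Our algorithms are deterministic, and return the trees or tours together with the partition. The numbers $K,w_v$ are given in binary. Polynomial time refers to a fixed $\ve$, on which the exponent depends. As usual, we treat Euclidean lengths as exactly computable. Approximating them with a small relative error only affects the constants.}
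\end{remark}

\subsection{Approximation of optimal trees and tours}

\begin{theorem}\label{t:tree}
For every $\ve>0$, a solution of {\rm (CT)} with length $\leq(1+\ve)\OPT$ can be found in polynomial time.
\end{theorem}

\begin{theorem}\label{t:tour}
For every $\ve>0$, the following holds for the problem {\rm (VR)}.
\begin{itemize}
\item[(i)] A solution with length $\leq(\frac32+\ve)\OPT$ can be found in polynomial time.
\item[(ii)] A solution with length $\leq(1+\ve)\OPT+A\max_v|x_v|$ can be found in polynomial time. Here $A$ depends only on $\ve$.
\item[(iii)] Given $\rho\in\,]0,1]$, tours serving all customers, with loads $\leq(1+\rho)K$ and total length $\leq(1+\ve)\OPT$, can be found in time polynomial in the input size and in $1/\rho$.
\end{itemize}
\end{theorem}

The constant $3/2$ is optimal, by a well known argument. Place all customers at one point, with total demand $2K$. Then every tour has the same length, and it is NP-hard to decide whether two tours suffice or three are needed. This obstruction requires large numbers. Indeed, taking $\rho=1/(2K)$ in (iii), one obtains an approximation scheme with no excess load whenever $K$ is polynomially bounded.

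\subsection{An auxiliary problem}

Both theorems will be reduced to a problem with only a bounded number of load constraints. It has a {\it tree version}, used for (CT), and a {\it path version}, used for (VR).

\begin{definition}
A {\bf link} from a point $a$ to a point $b$, serving a set $S$ of customers, is a tree with vertex set $S\cup\{a,b\}$. Here $a,b$ count as distinct vertices, even if their positions coincide. In the path version, this tree must be a path with endpoints $a,b$.
\end{definition}

Consider $n\leq N$ customers and labels $j\in\{1,\ldots,J\}$. Each label comes with two points $a_j,b_j$ and an integer $m_j\in[0,N]$. Each customer $v$ comes with a set of allowed labels, and with a vector $c_{vj}\in\{0,\ldots,N\}^D$ for each of them. A vector $L\in\Z^D$ is also given.

\begin{itemize}
\item[{\bf (OL)}] Give each customer $v$ an allowed label $\sigma(v)$, so that
\begin{equation}\label{count}
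\sum_v c_{v,\sigma(v)}~=~L.
\end{equation}
For each $j$ with $m_j\geq1$, split $\sigma^{-1}(j)$ into $m_j$ sets, possibly empty, and serve each set by a link from $a_j$ to $b_j$. Minimize the total length of all links.
\end{itemize}

Customers whose label has $m_j=0$ need not be served. We call the components of the sum in (\ref{count}) {\it counters}, and denote the minimum length by $\opt$.

\begin{theorem}\label{t:link}
Fix $J,D,R$ and $\delta\in\,]0,1]$, and assume that all given points lie within distance $2R$ of the origin. For both versions of {\rm (OL)}, in time $N^{O(1)}$ one can decide whether a solution exists, and if so find one with length $\leq(1+\delta)\,\opt+\delta$.
\end{theorem}

Since there are only $N^{O(1)}$ relevant vectors $L$, one may also impose inequalities on the counters.

\section{Properties of link configurations}

Fix an integer $g\geq36/\delta$. Dilate the plane by the factor $s\doteq12gJN/\delta$, and move each given point to a nearest point of $g\Z^2$. A solution of (OL) has at most $2JN$ edges, so this rounding changes its length by at most $4gJN=\delta s/3$. It thus suffices to solve the rounded instance within a factor $1+\delta$. In Sections 3 and 4, $\opt$ refers to the rounded instance.

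\subsection{Walls and portals}

The {\it grid lines}, on which one coordinate lies in $g\Z-\frac12$, cut the plane into squares of side $g$ called {\it blocks}. Each block contains exactly one point of $g\Z^2$. Let $G$ be the graph on $\Z^2$ where two vertices are joined if they lie in the same block, or if they lie in different blocks and have distance $1$. Edges of the second kind are called {\it gates}.

If $x,y\in g\Z^2$, the segment $xy$ crosses $\nu\leq2|x-y|/g$ grid lines. Replace each crossing by a gate whose ends have distance $<1$ from the crossing point, using two consecutive gates at a corner of blocks. Joining successive gates inside the blocks, we obtain a path $\gamma(x,y)$ in $G$. It crosses the same grid lines, once each, and
\begin{equation}\label{gam}
|\gamma(x,y)|~\leq~|x-y|+3\nu~\leq~(1+6/g)\,|x-y|.
\end{equation}

All given points lie in a square made of $2^k\times2^k$ blocks, with $k=O(\log N)$. Shift its lower left corner by $-g(s_1,s_2)$, where $s_1,s_2$ are independent and uniform in $\{0,\ldots,2^k-1\}$. The {\it root square} has this new corner and twice the side. Divide it recursively into four equal children, down to single blocks. From now on, a {\it square} means a square of this dissection.

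A {\it wall} is the common side of two children of one square. Each side of a square lies in a single wall, or on the outer boundary. All walls on a grid line $\Gamma$ have the same length $\lambda(\Gamma)$, and $\lambda(\Gamma)\geq g2^i$ with probability $2^{-i}$, for $0\leq i\leq k$. Hence
\begin{equation}\label{prob}
{\mathbb P}\bigl[\lambda(\Gamma)\geq t\bigr]~\leq~\frac gt\,,\qquad\qquad
{\mathbb E}\bigl[\lambda(\Gamma)\bigr]~\leq~g(k+1)~\doteq~p.
\end{equation}

A wall $W$ of length $\lambda$ is crossed by $\lambda$ gates. The first and the last are its {\it end gates}. Among the others we fix at most $p$ {\it portals}, so that each of these other gates is within distance $\lambda/p$ of a portal. On either side of $W$, the endpoints of the gates are joined by a straight path of unit edges, called a {\it rail}. We observe that
\begin{equation}\label{rail}
\hbox{\it each edge of a rail lies inside a block, or is an end gate of another wall.}
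\end{equation}
Indeed, a perpendicular grid line through an interior point of $W$ carries walls shorter than $\lambda$. Two of these walls end on $W$, and the rails cross them at distance $1/2$ from that endpoint.

\subsection{Configurations}

Let a labeling $\sigma$ be given, and let $m_j\geq1$. The {\it sites} of $j$ are the positions of $a_j$, of $b_j$, and of the customers with label $j$.

\begin{definition}
A {\bf configuration} for the label $j$ is a triple $(H,f,E)$ such that:
\begin{itemize}
\item[(i)] $H$ is a set of edges of $G$ in the root square, and $f$ is an integer flow on $H$, which may vanish on some edges. Its net outflow at a vertex $x$ is $m_j({\bf 1}_{x=a_j}-{\bf 1}_{x=b_j})$.
\item[(ii)] $E$ is a set of segments, called {\bf chords}, each joining two distinct sites of $j$. In the path version $E=\emptyset$.
\item[(iii)] The sites of $j$ and the edges in $H\cup E$ form a connected graph.
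\end{itemize}
Setting $\tau(0)\doteq2$ and $\tau(t)\doteq|t|$ for integers $t\neq0$, the {\bf cost} of the configuration is
$$\sum_{e\in H}|e|\,\tau\bigl(f(e)\bigr)+\sum_{e\in E}|e|.$$
\end{definition}

\begin{lemma}\label{l:decode}
From a configuration for $j$ one can compute $m_j$ links from $a_j$ to $b_j$, serving the customers with label $j$, whose total length does not exceed its cost.
\end{lemma}

\pf Replace each $e\in H$ by $|f(e)|$ arcs in the direction of the flow, or by two opposite arcs if $f(e)=0$. Add $m_j$ auxiliary arcs from $b_j$ to $a_j$. Every component now has an Euler circuit. Removing the auxiliary arcs, the circuit through $a_j$ breaks into $m_j$ walks from $a_j$ to $b_j$. Assign each customer whose site lies on these walks to one walk through that site. Shortcut each walk to the customers assigned to it. In the path version this concludes the proof.

In the tree version, shortcut every other circuit to the sites that it contains. By (ii) and (iii), the resulting edges and the chords connect each remaining site to a site on the walks. Among them choose a forest which does the same, with exactly one site of the walks in each tree. Attach each tree to a link having a vertex at that site. Customers sharing a site are joined by edges of length zero. \eop

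\subsection{The bypass}

\begin{lemma}\label{l:bypass}
Consider a configuration and a wall $W$ of length $\lambda$. Assume that the fluxes $f_1,\ldots,f_h$ through the portals of $W$ satisfy $\sum_i|f_i|\leq F$, with $F\geq1$. Set $q\doteq\lceil F/p\rceil$. Changing the configuration only on the rails, the portals and the last gate of $W$, one can obtain new portal fluxes $\tilde f_i$ with
\begin{equation}\label{quant}
\tilde f_i\in q\Z\,,\qquad\qquad\sum_i|\tilde f_i|~\leq~2pq.
\end{equation}
The cost increases by at most $2F(1+\lambda/p)$.
\end{lemma}

\pf We may take $W$ vertical, with gates oriented from left to right and portals numbered upward. Let $r_i\in\{0,\ldots,q-1\}$ be the remainder of $f_1+\cdots+f_i$ modulo $q$, with $r_0=0$.

Send $r_i$ units up the left rail, from the $i$-th portal to the next one, and $r_i$ units down the corresponding part of the right rail. For $i=h$, use the last gate in place of the next portal, and add $r_h$ to its flux. Set
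$$\tilde f_i~\doteq~f_i+r_{i-1}-r_i~\in~q\Z.$$
The net outflow at every vertex is unchanged. We add to $H$ the edges which now carry a nonzero flux. Each new edge is joined along the rails to a portal with $f_i\neq0$, hence the graph remains connected.

Since $h\leq p$ and $q-1<F/p$, we have
$$\sum_i|\tilde f_i|~\leq~F+p(q-1)~\leq~2F~\leq~2pq.$$
Finally, $\tau(t+t')\leq\tau(t)+|t'|$ for all integers $t,t'$. The additional cost is thus at most $2\lambda(q-1)\leq2\lambda F/p$ on the rails, and at most $(p+1)(q-1)\leq2F$ on the gates of $W$. \eop

For example, if $q=4$, the fluxes $5,-2,7$ produce the remainders $1,3,2$. The new fluxes are $4,-4,8$, and two more units pass through the last gate.

\begin{definition}
A configuration is {\bf light} if the following holds.
\begin{itemize}
\item[(i)] On each wall, $H$ contains only portals and end gates, and the portal fluxes satisfy (\ref{quant}) for some integer $q\geq1$.
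\item[(ii)] For each square, at most $1000\,g^2$ chords have exactly one end in it.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:light}
Let $\sigma$ be the labeling of an optimal solution. For some shift $(s_1,s_2)$, the labels with $m_j\geq1$ admit light configurations with total cost $\leq(1+\delta)\,\opt$.
\end{lemma}

\pf {\bf 1.} Fix a label $j$, and call $Y$ the total length of its links. Each link contains a path from $a_j$ to $b_j$. We regard these paths as $m_j$ walks on the set of sites. Let $E_0$ be a set of chords of minimum length which, together with the walks, connects all sites. The walks and $E_0$ have total length $\leq Y$. In the path version $E_0=\emptyset$.

Call a chord $e\in E_0$ {\it bad} if it crosses a grid line $\Gamma$ with $\lambda(\Gamma)>g|e|$. By (\ref{prob}), this has probability at most $(2|e|/g)\cdot|e|^{-1}=2/g$. Replace each bad chord by a closed walk that traverses it twice. Call $E$ the set of remaining chords.

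\step{2} We check that $E$ satisfies (ii). Let $Q$ be a square of side $\lambda$. A chord in $E$ with exactly one end in $Q$ crosses a wall of length $\geq\lambda$. Hence it has length at least $\ell\doteq\lambda/g$.

Divide $Q$ into $36g^2$ equal cells, each of diameter $\leq\ell/4$. Divide the circle of directions into $26$ arcs of length $\leq1/4$. If (ii) fails, there are two such chords $uv$ and $u'v'$, with $u,u'$ in the same cell, and with $v-u$, $v'-u'$ pointing into the same arc. Assume $|u-v|\leq|u'-v'|$. Then $|u-u'|<|u'-v'|$, and
$$|v-v'|~\leq~\frac\ell4+\bigl(|u'-v'|-|u-v|\bigr)+\frac{|u-v|}4~<~|u'-v'|.$$
If deleting $u'v'$ from $E_0$ disconnects the sites, one of the shorter segments $uu'$, $vv'$ reconnects them. In all cases we contradict the minimality of $E_0$.

\step{3} In all walks, replace each segment $xy$ by the path $\gamma(x,y)$. For a wall $W$ of length $\lambda_W$, call $F_W$ the number of passages of these walks through its gates. Whenever a passage uses neither a portal nor an end gate, divert it along the rails through the nearest portal. Each diversion costs at most $2\lambda_W/p$. By (\ref{rail}), it crosses other walls only at end gates.

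Let $H$ be the set of edges now traversed, and let $f$ be the net flux. An edge $e\in H$ is traversed at least $\tau(f(e))$ times. Therefore $(H,f,E)$ is a configuration whose cost is at most the length of the walks plus the length of $E$.

Apply Lemma \ref{l:bypass}, with $F=F_W$, to each wall with $F_W\geq1$. Again by (\ref{rail}), a bypass does not affect the portals of any other wall. The final configuration is thus light.

\step{4} The diversions and the bypasses cost at most $\sum_WF_W(2+4\lambda_W/p)$. To estimate this sum, list all crossings of grid lines by the original $m_j$ walks and, twice, by all chords of $E_0$. This list does not depend on the shift, and has at most $4Y/g$ entries. By (\ref{prob}), each entry contributes at most $6$ on average. Recalling (\ref{gam}) and step 1, the expected cost of the configuration is at most
$$\Bigl(1+\frac6g\Bigr)\Bigl(1+\frac2g\Bigr)Y+\frac{24}g\,Y~\leq~\Bigl(1+\frac{36}g\Bigr)Y~\leq~(1+\delta)Y.$$
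Summing over $j$, and choosing a shift no worse than the average, we obtain the lemma. \eop

\section{Proof of Theorem \ref{t:link}}

To keep track of connectivity we use a result of Bodlaender, Cygan, Kratsch and Nederlof \cite[Section 3]{BCKN}. The {\it join} of two partitions is their finest common coarsening.

\begin{lemma}\label{l:rank}
Let ${\cal A}$ be a family of partitions of a finite set $U$, each with a cost. In time polynomial in $\#{\cal A}$ and $2^{\#U}$, one can select at most $2^{\#U}$ of its members, with the following property. If $\pi\in{\cal A}$ has join $\{U\}$ with some partition $\pi'$, then so does a selected member whose cost is no larger.
\end{lemma}

We try all $4^k=N^{O(1)}$ shifts. For each of them we run the following dynamic program, and at the end we keep the cheapest result. Let $B=N^{O(1)}$ be an a priori upper bound on $2\,\opt$. Since the edges of $G$ have length $\geq1$, the fluxes in Lemma \ref{l:light} have size at most $B$. The integers $q$ can also be taken $\leq B$.

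\step{1} A {\it partial solution} in a square $Q$ assigns allowed labels to the customers in $Q$. Moreover, for each $j$ with $m_j\geq1$, it specifies the edges of $H$ with their fluxes, and the chords, that have at least one end in $Q$. We require that the prescribed net outflow holds at all vertices in $Q$, and that each end of a chord in $Q$ is a site of $j$. An edge or chord with exactly one end in $Q$ is said to {\it leave} $Q$. It contributes half of its cost.

The {\it interface} of a partial solution consists of the vector $\sum_{x_v\in Q}c_{v,\sigma(v)}$ and, for each label, the leaving chords and the leaving gates with their fluxes. We call it {\it permitted} if, for each label, there are at most $1000\,g^2$ leaving chords, and on each side of $Q$:
\begin{itemize}
\item only portals and end gates are used, with fluxes of size $\leq B$;
\item the portal fluxes satisfy (\ref{quant}) for some $q\leq B$.
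\end{itemize}
Light configurations with fluxes bounded by $B$ have permitted interfaces in all squares.

The number of vectors $y\in\Z^p$ with $\sum_i|y_i|\leq2p$ is at most $2^p\binom{3p}p\leq2^{4p}$. For one label and one side of $Q$, there are thus at most $2^{p+2}\cdot B\cdot2^{4p}\cdot(2B+1)^2$ possibilities. The chords and the counters allow $N^{O(1)}$ choices. Since $p=O(\log N)$, the number of permitted interfaces is $N^{O(1)}$.

\step{2} Take the disjoint union of the graphs of all labels with $m_j\geq1$, and join each $a_j$ to one new vertex $*$. All these graphs are connected if and only if the resulting graph is connected.

Let $U$ consist of $*$ and of the labeled edges and chords leaving $Q$. This set is determined by the interface, and $\#U=O(p)$. Regard each leaving edge or chord as ending at a new vertex at its midpoint. We only consider partial solutions in which every component contains an element of $U$. Each of them induces a partition of $U$. Given the part of a solution outside $Q$, with the same property, the whole graph is connected exactly when the two induced partitions have join $\{U\}$.

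\step{3} Proceeding from smaller to larger squares, we store at most $2^{\#U}=N^{O(1)}$ partial solutions for each permitted interface.

In a block, all customers have the same position. Their labels matter only through the set of labels used and the values of the counters. The attainable pairs can be listed by adding one customer at a time. A block meets a bounded number of edges of $G$, and every chord with an end in it leaves it. Hence all candidates with fluxes of size $\leq B$ can be enumerated in time $N^{O(1)}$.

In a larger square, the candidates are obtained by combining four stored partial solutions, one for each child. These must agree on the edges and chords joining two children.

In both cases, for each permitted interface, we apply Lemma \ref{l:rank} to the candidates and store the selected ones. In the root square we return a cheapest stored solution with counters $L$ and nothing leaving, if there is one. It consists of a labeling and of configurations, which Lemma \ref{l:decode} turns into a solution of (OL).

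\step{4} Assume that (OL) has a solution. Take the shift and the configurations of Lemma \ref{l:light}, and modify them as the squares are processed. When $Q$ is reached, the parts in its children are already stored, so the part in $Q$ is a candidate. By Lemma \ref{l:rank}, it can be replaced by a stored one with the same interface, without losing connectivity or increasing the cost. This leaves unchanged the interfaces of all squares not contained in $Q$. By induction, the program returns a solution of cost $\leq(1+\delta)\,\opt$. \eop

\section{Properties of nearly optimal networks}

We now return to (CT) and (VR). From here on, $1/\ve\geq2$ is an integer and
\begin{equation}\label{par}
R\doteq3^{1/\ve},\qquad\qquad\mu\doteq\frac\ve R\,,\qquad\qquad\eta\doteq\ve\mu.
\end{equation}
The letter $C$ denotes absolute constants. It suffices to prove the theorems with $C\ve$ in place of $\ve$. To {\it guess} a quantity means to try all of its polynomially many values, and keep the shortest admissible output. Theorem \ref{t:link} will always be used with $\delta=\ve$.

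\begin{lemma}\label{l:ring}
For $u\in V$ and $i\in\Z$, set $r_i\doteq R^i|x_u|$ and $V_i\doteq\{v\in V\,;~r_i\leq|x_v|<r_{i+1}\}$. For both problems, some choice of $u$ yields
$$\sum_i\OPT(V_i)~\leq~(1+2\ve)\,\OPT.$$
\end{lemma}

\pf First take $r_i=R^{i+\theta}$, with $\theta$ uniform in $[0,1[\,$. In an optimal solution, delete each edge $vv'$ joining customers in different sets $V_i$. For (VR), join both ends to the origin. For (CT), join to the origin the end that has been cut off. Every resulting tour or branch serves a single set $V_i$.

The length increases by at most $2r_i$, where $r_i$ is any radius between $|x_v|$ and $|x_{v'}|$. For each edge, the expected increase is at most
$$\Bigl|\int_{|x_v|}^{|x_{v'}|}2r\,\frac{dr}{r\ln R}\Bigr|~\leq~2\ve\,|x_v-x_{v'}|.$$
So some $\theta$ gives the desired bound. Increasing $\theta$ until some $r_i$ equals some $|x_u|$ does not change the partition. \eop

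Guessing $u$ and rescaling, we are reduced to {\it normalized} instances, where $1\leq|x_v|\leq R$ for all $v$. In these instances every nonempty tour or tree has length $\geq1$.

We recall that a minimum spanning tree of distinct points in the plane has degrees $\leq6$, because adjacent edges form angles $\geq\pi/3$. Repeated points can be attached as paths of length zero. We shall therefore always use minimum spanning trees with degrees $\leq7$.

\begin{lemma}\label{l:split}
Let $T$ be a tree with degrees $\leq7$, whose edges have length $\leq\ell$. Deleting at most $|T|/\ell$ edges, one can split $T$ into subtrees of length $\leq14\ell$.
\end{lemma}

\pf Choose a root. As long as possible, detach a minimal subtree of length $\geq\ell$ that consists of a vertex and all of its descendants. By minimality, its length is at most $7(\ell+\ell)$. What remains at the end has length $<\ell$. \eop

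\begin{definition}
A {\bf skeleton} is a graph whose vertices are placed at points of $\ve\eta\,\Z^2$, not necessarily distinct, within distance $2R$ of the origin. One vertex, the root, lies at the origin. For {\rm (VR)} the graph is a cycle. For {\rm (CT)} it is a tree, with a loop added at each vertex.

A customer is {\bf close} to an edge of the skeleton if it lies within distance $15\eta$ of both ends. A {\bf frame} on the skeleton consists of one link for each edge, joining its ends and serving only customers close to it.
\end{definition}

\begin{lemma}\label{l:skel}
A normalized instance admits a feasible partition $S_1,\ldots,S_M$, with $M\leq2\,\OPT$, and frames $X_1,\ldots,X_M$ on skeletons with $h_1,\ldots,h_M$ vertices, such that
\begin{equation}\label{skel}
h_i~\leq~\frac{CR}{\ve\eta}\,,\qquad\sum_ih_i~\leq~\frac{C\,\OPT}\eta\,,\qquad\sum_i|X_i|~\leq~(1+C\ve)\,\OPT.
\end{equation}
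For {\rm (VR)}, the frame $X_i$ serves $S_i$. For {\rm (CT)}, the vertices of its skeleton other than the root are matched to distinct customers of $S_i$, at distance $\leq\ve\eta$, and $X_i$ serves the other customers of $S_i$.
\end{lemma}

\pf {\bf 1.} Apply Lemma \ref{l:split}, with $\ell=2R/\ve$, to each tree of an optimal solution, or to each tour opened at the origin. Reconnect the pieces to the origin, at a cost $\leq2R$ per deleted edge, and discard those with no customers. We obtain a solution of length $\leq(1+\ve)\OPT$, in which every tree or tour $T$ satisfies $1\leq|T|\leq30R/\ve$. It remains to construct, for each $T$, a skeleton with at most $C|T|/\eta$ vertices and a frame of length $\leq(1+C\ve)|T|$.

\step{2} If $T$ is a tour, cut it into $\lceil|T|/\eta\rceil$ arcs of length $\leq\eta$, starting at the origin. Move the cut points to nearest points of $\ve\eta\,\Z^2$. Each arc yields a link which is longer by at most $2\ve\eta$.

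\step{3} If $T$ is a tree, we may take it to be a minimum spanning tree, rooted at the origin. Delete the edges longer than $\eta$, and apply Lemma \ref{l:split} with $\ell=\eta$ to each component. In all, at most $2|T|/\eta$ edges are deleted, and the pieces have length $\leq14\eta$. Mark the origin and both ends of each deleted edge. Then mark the lowest common ancestor of each pair of marked vertices. This at most doubles their number.

Consider a component $T'$ of the forest of unmarked vertices. It has one marked neighbor above it and at most one below it. Together with these neighbors, it lies in a single piece.

The skeleton joins each marked vertex $b$, other than the root, to its nearest marked proper ancestor $a$. The corresponding link is either the edge $ab$ of $T$, or the component $T'$ between $a$ and $b$ with its two attaching edges. The components with no marked neighbor below are assigned to the loop at their upper neighbor. Finally, move the marked vertices to nearest points of $\ve\eta\,\Z^2$, at a cost $\leq7\ve\eta$ each. Each moved vertex is matched to the customer it came from. Every unmarked customer is close to its edge. \eop

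The next lemma shows that, for frames on one skeleton, only the total load matters.

\begin{lemma}\label{l:bal}
Consider $m$ frames on the same skeleton, serving disjoint sets of customers, with total length $Y$ and total load $\leq m\kappa$. In polynomial time one can find $m$ frames on this skeleton, each with load $\leq\kappa$, with total length $\leq(1+5\ve)Y+C\ve m$. They serve the same customers, except for at most $m$ which are set aside. If all demands equal $1$ and $\kappa$ is an integer, none is set aside.
\end{lemma}

\pf {\bf 1.} Only the edges $ab$ having some close customer are relevant. In a link $X$ for such an edge, any two vertices have distance $\leq30\eta$. In the tree version we first replace each link by a minimum spanning tree.

Set $\ell\doteq30\eta/\ve$. If $|X|>\ell$, use Lemma \ref{l:split} to split $X$ into at most $2|X|/\ell$ pieces. Join each piece to $a$, by one edge in the tree version and by two edges from its ends in the path version. Then add the edge $ab$. The length increases by at most
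$$60\eta\cdot\frac{2|X|}\ell+30\eta~\leq~5\ve|X|.$$

Every link is now represented by a {\it core}, which is a link of length $\leq\ell$, together with some {\it appendages} attached at $a$, of length $\leq15\ell$. In the path version the appendages are closed walks. They may pass through $b$. At the end, we recover true links by shortcutting or by taking spanning trees.

An appendage can be moved to any other frame at no cost. Moreover, any subset of the customers of one of these initial cores or appendages can be served by a closed walk from $a$ of length $\leq30\ell$, obtained by doubling and shortcutting. All appendages created below will be of this form.

\step{2} Initially all frames are {\it active}. We maintain the property that their average load is $\leq\kappa$. Suppose that an active frame $P$ has load $>\kappa$. Then another active frame $P'$ has load $<\kappa$.

Go through the edges of the skeleton in some order, exchanging the corresponding links of $P$ and $P'$. This costs nothing. After all exchanges $P'$ would have load $>\kappa$. Stop just before the first exchange that would bring its load to $\kappa$ or more, and let $ab$ be the edge concerned.

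In the link of $P$ for this edge, replace the core by the single edge $ab$ and by an appendage serving its customers. Now transfer the customers of this link to $P'$, one at a time and one appendage after another, until the load of $P'$ first becomes $\geq\kappa$. If it exceeds $\kappa$, set the last customer aside. With unit demands and integer $\kappa$, this does not occur.

At most one appendage is divided. Hence the total length increases by at most $90\ell\leq C\ve$. Declare $P'$ inactive. Its load is $\leq\kappa$, and the total load of the active frames has dropped by at least $\kappa$. After at most $m$ such steps, no frame has load $>\kappa$. \eop

\section{Proof of Theorem \ref{t:tree}}

By Lemma \ref{l:ring} we may assume that the instance is normalized.

\step{1} The number of skeletons $t$ satisfying the first bound in (\ref{skel}) depends only on $\ve$. For each of them, guess the number $m_t$ of frames on $t$ in Lemma \ref{l:skel}. Only skeletons with $m_t\geq1$ are retained. If $t$ has $h_t$ vertices, set $\kappa_t\doteq K-(h_t-1)$.

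Consider the tree version of (OL), with two kinds of labels.
\begin{itemize}
\item For each edge $e$ of $t$, the label $(t,e)$ is allowed for the customers close to $e$. It requires $m_t$ links between the ends of $e$.
\item For each vertex $a$ of $t$ other than the root, the label $(t,a)$ is allowed for the customers within distance $\ve\eta$ of $a$. It requires no links.
\end{itemize}
By means of counters, we impose that each label $(t,a)$ is used exactly $m_t$ times. We also impose that, for each $t$, the labels $(t,e)$ are used at most $m_t\kappa_t$ times altogether.

By Lemma \ref{l:skel}, this problem has a solution of length $\leq(1+C\ve)\OPT$. Since $\OPT\geq1$, Theorem \ref{t:link} finds a solution with a bound of the same form.

\step{2} For each $t$, assemble the links arbitrarily into $m_t$ frames, and apply Lemma \ref{l:bal} with $\kappa=\kappa_t$. No customer is set aside. Since $\sum_tm_t\leq2\,\OPT$, the total length is still $\leq(1+C\ve)\OPT$.

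To each frame $X$ on $t$, add one customer with label $(t,a)$ for every vertex $a$ other than the root. We obtain a set $S$ of at most $K$ customers, and these sets form a partition of $V$.

The frame $X$ is a connected graph on the vertices of $t$ and the customers that it serves. Take a minimum spanning tree of these points, and move each vertex $a$ to the customer added for it. This shows that
$$\MST(S)~\leq~|X|+7\ve\eta\,h_t\,.$$
By (\ref{skel}), the last terms add up to at most $C\ve\,\OPT$. The total length is thus $\leq(1+C\ve)\OPT$, as required. \eop

\section{Proof of Theorem \ref{t:tour}}

We divide all demands by $K$, so that the capacity is $1$.

\subsection{The case of many tours}

\begin{lemma}\label{l:many}
For a normalized instance of {\rm (VR)}, a solution of length $\leq(1+C\ve)\OPT+A_0$ can be found in polynomial time. Here $A_0$ depends only on $\ve$.
\end{lemma}

\pf {\bf 1.} Consider the $M\leq2\,\OPT$ frames of Lemma \ref{l:skel}. Call a customer {\it big} if $w_v>\mu$, and {\it small} otherwise. Each frame serves at most $1/\mu$ big customers.

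Cover the disc of radius $R$ by $Z$ disjoint square cells of side $\eta$, where $Z$ depends only on $\ve$. If a cell contains $n'\geq1$ big customers, sort them by decreasing demand. Divide them into consecutive {\it batches} of $\lceil\mu^2n'\rceil$ customers, the last batch being possibly smaller. There are at most $\mu^{-2}$ batches in each cell.

The first batches of all cells contain at most $\mu M+Z$ customers. We serve each of these by a separate tour, at a total cost $\leq2\ve M+2RZ$.

\step{2} A {\it type} $t$ is a skeleton satisfying the first bound in (\ref{skel}), together with a list of at most $1/\mu$ {\it slots}. Each slot names a batch, whose cell must come within distance $15\eta$ of a vertex of the skeleton. The {\it size} of a slot is the smallest demand in its batch. Call $\kappa_t$ the difference between $1$ and the sum of these sizes.

The number of types is bounded in terms of $\ve$. Each of the $M$ frames has a type, with one slot for each of its big customers. Its small customers then have load $\leq\kappa_t$. Guess the number $m_t$ of frames of each type, and retain only the types with $m_t\geq1$.

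Consider the path version of (OL), for the small customers only. For each edge $e$ of the skeleton of $t$, the label $(t,e)$ requires $m_t$ links between the ends of $e$. It is allowed for $v$ if $v$ is close to $e$ and $w_v\leq\kappa_t$. In this case it adds $\lfloor nw_v/\kappa_t\rfloor$ to a counter associated with $t$. We require that this counter be $\leq nm_t$.

Shortcutting the big customers in the $M$ frames gives a solution. Hence Theorem \ref{t:link} finds one with length $\leq(1+C\ve)\OPT$.

\step{3} For each $t$, assemble the links into $m_t$ frames. Their total load is at most
$$\frac{\kappa_t}n\,(nm_t+n)~=~(m_t+1)\kappa_t\,.$$
Add one frame with no customers and no slots, whose length is bounded in terms of $\ve$. Then apply Lemma \ref{l:bal} with $\kappa=\kappa_t$. The resulting frames are tours through the origin. Their total number $M'$ exceeds $M$ by at most the number of types.

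At most $M'$ small customers have been set aside. Group them within each cell, in sets of at most $1/\mu$, and serve each set by one tour. This costs at most
$$2R(\mu M'+Z)+2\eta M'~\leq~4\ve M'+2RZ.$$

\step{4} The number of slots naming a given batch equals its cardinality. We can thus assign the customers of the next batch in the same cell to distinct slots among these. Their demands do not exceed the size of the slots, so all loads remain $\leq1$. Each of them is reached by a detour of length $\leq34\eta$ from a vertex of the skeleton. The detours cost at most $34\eta M/\mu=34\ve M$. All customers are now served, and adding up the costs we obtain the lemma. \eop

Apply Lemma \ref{l:many} to each nonempty set $V_i$ in Lemma \ref{l:ring}. After scaling back, the additive errors sum to at most $A_0\sum_{V_i\neq\emptyset}r_i\leq2A_0\max_v|x_v|$. This proves part (ii) of Theorem \ref{t:tour}.

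For parts (i) and (iii) it suffices to treat normalized instances. If $\OPT\geq A_0/\ve$, both follow from Lemma \ref{l:many}. Otherwise, an optimal solution $S_1,\ldots,S_m$ consists of $m\leq A_0/\ve$ tours. We run the algorithms for both cases, and keep the shorter output.

\subsection{The case of few tours}

Guess $m$. We use the path version of (OL) with labels $i=1,\ldots,m$, each requiring a single link from the origin to itself.

To prove (iii), let a customer with label $i$ add $\lfloor nw_v/\rho\rfloor$ to the $i$-th counter, and require that each counter be $\leq n/\rho$. The optimal tours satisfy these constraints. Theorem \ref{t:link} yields tours of length $\leq(1+C\ve)\OPT$, with loads $\leq\frac\rho n\bigl(\frac n\rho+n\bigr)=1+\rho$.

To prove (i), we shall arrange that the rounding error in each tour is smaller than the demand of one customer, who is located near another tour.

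\step{1} Call a customer {\it heavy} if $w_v>1/m$, and {\it ordinary} otherwise. There are at most $m^2$ heavy customers. Guess the set $S_i$ containing each of them.

Cover the disc of radius $R$ by $Z'$ disjoint square cells of side $\ve/m$, where $Z'$ is bounded in terms of $\ve$. For each cell $Q$, guess the set $I_Q$ of indices $i$ such that $S_i$ has an ordinary customer in $Q$. For $i\in I_Q$, guess one such customer $u(Q,i)$ having the largest demand, and call this demand $\omega(Q,i)$.

The heavy customers and the customers $u(Q,i)$ are allowed only the label of their optimal tour. Any other customer $v$ in $Q$ is allowed the labels $i\in I_Q$ with $w_v\leq\omega(Q,i)$. An ordinary customer $v$ in $Q$ with label $i$ adds
$$\left\lfloor nmZ'\,\frac{w_v}{\omega(Q,i)}\right\rfloor$$
to a counter indexed by $(Q,i)$. We guess the values of all counters in the optimal solution, and impose them exactly. Theorem \ref{t:link} yields tours $T_1,\ldots,T_m$, with total length $Y\leq(1+C\ve)\OPT$.

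\step{2} Call $e(Q,i)$ the load of the ordinary customers in $Q$ served by $T_i$, minus the corresponding load in $S_i$. The counters agree, and both solutions serve all customers in $Q$. Therefore
\begin{equation}\label{err}
|e(Q,i)|~\leq~\frac{\omega(Q,i)}{mZ'}\,,\qquad\qquad\sum_{i\in I_Q}e(Q,i)~=~0.
\end{equation}

Construct a multigraph on $\{1,\ldots,m\}$. For each cell $Q$ and each pair of distinct indices $i,j\in I_Q$, it has an edge $ij$ of weight $\min\{\omega(Q,i),\omega(Q,j)\}$. Call $W_i$ the largest weight of an edge at $i$, with $W_i=0$ if $i$ is isolated. We claim that
\begin{equation}\label{err2}
|e(Q,i)|~\leq~W_i/Z'\qquad\hbox{for all $Q$ and all $i\in I_Q$}.
\end{equation}
If $\omega(Q,i)\leq W_i$, this follows from the inequality in (\ref{err}). In the opposite case, the definition of $W_i$ forces $\omega(Q,j)\leq W_i$ for every other $j\in I_Q$. By (\ref{err}) we then have $|e(Q,i)|\leq\sum_{j\neq i}|e(Q,j)|\leq W_i/Z'$.

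Summing (\ref{err2}) over all cells, we see that $T_i$ has load $\leq1+W_i$.

\step{3} Let ${\cal F}$ be a spanning forest of maximum weight in this multigraph. At each non-isolated vertex $i$, it contains an edge of weight $W_i$. Otherwise, such an edge could be added, or exchanged for a lighter edge of ${\cal F}$ at $i$. Let $Q_i$ be the cell of this edge, and remove the customer $u(Q_i,i)$ from $T_i$. Its demand is at least $W_i$, so all tours now have load $\leq1$.

We have removed at most $m$ ordinary customers. Their total demand is at most $1$, hence one more tour can serve all of them.

\step{4} Color the vertices of ${\cal F}$ with two colors, so that adjacent vertices have different colors. For one of the colors, the tours $T_i$, taken before the removal, have total length $\leq Y/2$. Concatenate these tours at the origin.

The resulting closed path visits every cell $Q_i$. Indeed, the corresponding edge of ${\cal F}$ has an endpoint $j$ of the chosen color, and $T_j$ passes through $u(Q_i,j)$. Adding at most $m$ detours of length $\leq3\ve/m$, and then shortcutting, we obtain a tour through the removed customers of length $\leq Y/2+3\ve$.

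The final solution respects all capacities, and its length is at most
$$\frac32\,Y+3\ve~\leq~\Bigl(\frac32+C\ve\Bigr)\OPT.$$
This establishes (i), and with it Theorem \ref{t:tour}. \eop

\begin{remark}{\rm
The bypass uses the fact that walls are one-dimensional, and we make no claim in higher dimensions. We also do not determine the best ratio for spanning trees with arbitrary demands.}
\end{remark}

\end{document}
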